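# Location of the Path Supremum for Fractional Brownian Motions: the Exact Law as $H\to0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we determine the limiting distribution, as the Hurst exponent $H$ tends to $0$, of the location of the supremum of a fractional Brownian motion over $[0,1]$. The limit exists in total variation and is not uniform. Its moments are the explicit rational numbers which Fyodorov and Le Doussal predicted from the replica method and the freezing-duality conjecture; for instance, its variance is $9/100$. The proof shows that self-similarity and stationarity of the increments extend, in the limit, to a symmetry under smooth time changes, and that this symmetry determines the distribution. The same argument gives the averaged Gibbs measure at every temperature, and proves that it freezes at the self-dual one. We also prove the formula of Delorme and Wiese for the first-order correction to the arcsine law at $H=1/2$.

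## 1. Introduction

Fractional Brownian motions are the Gaussian members of the family of self-similar processes with stationary increments. They have been standard models for scale-invariant dependence since Mandelbrot and Van Ness (1968), and an introduction can be found in Embrechts and Maejima (2002). When the exponent $H\in(0,1)$ differs from $1/2$, they are neither Markov processes nor semimartingales, and very little about their extremes is known exactly.

In this paper, we study the location $\tau_H$ of the supremum of a fractional Brownian motion over $[0,1]$. Apart from the arcsine law at $H=1/2$, the rigorous results are structural. Molchan and Khokhlov (2004) proved inequalities for the density. Shen (2016) represented it, for general self-similar processes with stationary increments, as a mixture of explicit densities, and noted that the exact law for fractional Brownian motions is unknown. Mönch (2026) described the path near $\tau_H$ for $H<1/2$.

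The physics literature, on the other hand, contains two exact predictions. Delorme and Wiese (2015) computed the first-order term in $H-1/2$ from a formal path integral. Fyodorov and Le Doussal (2016) predicted all the moments of the location for the logarithmically correlated process which plays the role of a fractional Brownian motion with $H=0$ (Fyodorov, Khoruzhenko and Simm, 2016; Neuman and Rosenbaum, 2018). Their derivation has two conjectural steps. A formula for $n$-fold integrals is continued to $n=0$. The result, meant for high temperature, is then evaluated at the critical temperature and taken as the zero-temperature answer, following the freezing-duality conjecture of Fyodorov, Le Doussal and Rosso (2009).

We are not aware of a proof of either prediction. The closest results are those of Remy and Zhu (2020), who found the law of the total mass of Gaussian multiplicative chaos on an interval, and of Madaule, Rhodes and Vargas (2016), who proved freezing for fields with a small-scale cutoff. Near $H=1/2$, Bisewski, Dębicki and Rolski (2022) differentiated the expected value of the supremum.

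Our main goal is to prove that $\tau_H$ converges, as $H\to0$, to the law of Fyodorov and Le Doussal (Theorem 3.5 and Corollary 3.7). A smooth time change multiplies the process locally by a factor $1+O(H)$. In the natural normalization the supremum has order $1/H$, so this factor acts on it as a deterministic drift of order one. This gives an exact linear equation for each infinitesimal time change, and these equations determine all the moments. The formula of Delorme and Wiese is proved in Section 4.

## 2. Basic Settings

For a process $Y$, write $V_Y(s,t)=E(Y(s)-Y(t))^2$. Let $\{B_H(t)\}_{t\in\mathbb R}$ be the continuous centered Gaussian process with $B_H(0)=0$ and $V_{B_H}(s,t)=|s-t|^{2H}$. We use the normalization
$$X_H(s)=\sqrt{2/H}\,\big(B_H(s)-B_H(-1)\big),\qquad s\in[0,1],$$
which does not change the location of the supremum. For $s\ne t$ we have $V_{X_H}(s,t)=2/H+4\log|s-t|+o(1)$ as $H\to0$. This corresponds to the covariance $-2\log|s-t|$ used by Fyodorov and Le Doussal. The supremum norm on $[0,1]$ is denoted by $\|\cdot\|$.

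Fix $a,b\ge0$ and let $U(s)=a\log s+b\log(1-s)\le 0$, with $0\log0=0$. For an inverse temperature $\beta\in(0,\infty]$ and $x\in C[0,1]$, define the free energy
$$\Phi_\beta(x)=\frac1\beta\log\int_0^1e^{\beta(x(s)+U(s))}ds,\qquad \Phi_\infty(x)=\max_{[0,1]}(x+U).$$
We set $1/\infty=0$. Let $\langle\cdot\rangle_x$ be the average under the probability density proportional to $e^{\beta(x+U)}$. For $\beta=\infty$ it is the evaluation at the leftmost maximizer of $x+U$. Then
$$\langle y-x\rangle_x\le\Phi_\beta(y)-\Phi_\beta(x)\le\langle y-x\rangle_y. \tag{2.1}$$
In particular $\Phi_\beta$ is 1-Lipschitz. For deterministic continuous $h$, the maximizer of $X_H+h+U$ is almost surely unique (Kim and Pollard, 1990, Lemma 2.6).

Let $\tau_{H,\beta}$ be a random point whose conditional law given $X_H$ is $\langle\cdot\rangle_{X_H}$. Thus $\tau_H$ corresponds to $\beta=\infty$ and $a=b=0$.

Two standard Gaussian facts will be used. The first is the Sudakov–Fernique inequality: for continuous centered Gaussian processes $Y,Y'$ and continuous $h$,
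$$V_Y\le V_{Y'}\quad\Longrightarrow\quad E\Phi_\beta(Y+h)\le E\Phi_\beta(Y'+h). \tag{2.2}$$
Indeed, take $Y,Y'$ independent. For finite $\beta$, the derivative of $E\Phi_\beta(\sqrt u\,Y'+\sqrt{1-u}\,Y+h)$ in $u$ is $\beta/4$ times an average of $V_{Y'}-V_Y$. The case $\beta=\infty$ follows by a limit. The inequality also holds when $[0,1]$ is replaced by another compact metric space with a finite measure.

The second is the Cameron–Martin formula. Let $W$ be a Hermitian white noise and $c_H=\Gamma(2H+1)\sin(\pi H)/(2\pi)$. For real $g\in C_c^\infty(\mathbb R)$, with $\hat g(\omega)=\int e^{-i\omega t}g(t)dt$, put
$$B_H(t)=\sqrt{c_H}\int\frac{e^{it\omega}-1}{|\omega|^{H+1/2}}W(d\omega),\qquad N_H(g)=\frac1{2\pi\sqrt{c_H}}\int\overline{\hat g(\omega)}\,|\omega|^{H+1/2}W(d\omega). \tag{2.3}$$
Then $E[N_H(g)B_H(t)]=g(t)-g(0)$. Hence, if $g(-1)=0$, weighting by
$$D_H(g)=\exp\Big(\sqrt{H/2}\,N_H(g)-\tfrac12\sigma_H^2(g)\Big),\qquad \sigma_H^2(g)=\tfrac H2EN_H(g)^2,$$
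turns the law of $X_H$ into that of $X_H+g$. Since $c_H\sim H/2$,
$$\sigma_H^2(g)\to\frac1{4\pi^2}\int|\hat g(\omega)|^2|\omega|\,d\omega\qquad\text{as }H\to0. \tag{2.4}$$

As in Pimentel (2014), we recover the location from the response to a drift. Define
$$\Psi_H(h)=E\Phi_\beta(X_H+h)-E\Phi_\beta(X_H),\qquad h\in C[0,1].$$
Let $\mathcal P_d$ be the space of polynomials of degree at most $d$. Derivatives in polynomial directions are written $\Psi'(h)[g]$, $\Psi''(h)[g_1,g_2]$, and so on. For a polynomial kernel $K(s,t)=\sum K_{ij}s^it^j$, set $\Psi''(h)[K]=\sum K_{ij}\Psi''(h)[s^i,s^j]$.

**Lemma 2.1.** *Every sequence $H\to0$ has a subsequence along which $\Psi_H$ converges pointwise on $C[0,1]$. The limit $\Psi$ is 1-Lipschitz, is smooth on each $\mathcal P_d$, and satisfies $\Psi(h+c)=\Psi(h)+c$ for constants $c$. Along the subsequence, $E\tau_{H,\beta}^k\to\Psi'(0)[s^k]$ for every $k$.*

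*Proof.* Extend polynomials to $\mathbb R$ by multiplying them with a fixed smooth function which equals $1$ on $[0,1]$ and is supported in $(-1,2)$. For $g,h\in\mathcal P_d$,
$$\Psi_H'(h)[g]=E\langle g\rangle_{X_H+h}=E\big[\langle g\rangle_{X_H}D_H(h)\big].$$
The right side is an entire function of the coefficients of $h$. By (2.4) it is locally bounded, uniformly in $H\le1/2$. As $\Psi_H(0)=0$, Montel's theorem and a diagonal argument give a subsequence converging, with all derivatives, on every $\mathcal P_d$. The Lipschitz property extends the convergence to $C[0,1]$. ∎

We call such a $\Psi$ a *limit functional*. It will turn out to depend on $\beta$ only through
$$Q=Q(\beta)=\begin{cases}\beta+1/\beta,&0<\beta\le1,\\ 2,&1\le\beta\le\infty.\end{cases}$$

## 3. Supremum location of fractional Brownian motions with small exponent

We begin with the leading order of the free energy. Let $\psi_\beta(x)=\beta x^2$ for $0<x\le1/\beta$ and $\psi_\beta(x)=2x-1/\beta$ for $x>1/\beta$. For independent standard normal variables $\xi_j$, let
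$$r_m(\sigma)=\frac1\beta E\log\Big(\frac1m\sum_{j=1}^me^{\beta\sigma\xi_j}\Big),$$
read as $\sigma E\max_j\xi_j$ if $\beta=\infty$. This function is continuous, nonnegative and nondecreasing in $\sigma\ge0$. The solution of Derrida's random energy model states that
$$\frac{r_m(x\sqrt{2\log m})}{\log m}\to\psi_\beta(x)\qquad\text{as }m\to\infty,\quad x>0. \tag{3.1}$$
See Bovier (2006), which also treats the tree models used in the next proof.

**Lemma 3.1.** *As $H\to0$, $\;H\Phi_\beta(X_H)\to F(\beta):=\int_0^1\psi_\beta(x)\,x^{-1}dx$ in $L^2$.*

*Proof.* By the Gaussian Poincaré inequality, $\operatorname{Var}\Phi_\beta(X_H)\le\max_sEX_H(s)^2=O(1/H)$. So it suffices to treat the mean.

Place independent $N(0,\sigma_i^2)$ variables on the edges at level $i$ of an $m$-ary tree of depth $d$, and sum them along the branches. For two branches which separate at level $i$, the difference of the sums has variance $2\sum_{j\ge i}\sigma_j^2$. The free energy $A_1$ of this process, for the uniform probability on the branches, is given by $A_{d+1}=0$ and
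$$A_i=\frac1\beta\log\Big(\frac1m\sum_{j=1}^m e^{\beta(\sigma_i\xi_j+A_{i+1}^{(j)})}\Big), \tag{3.2}$$
where the $A_{i+1}^{(j)}$ are independent copies of $A_{i+1}$.

For the upper bound take $m=2$, $x_i=2^{-H(i-1)}$ and $\sigma_i=\sqrt{2\log2}\,x_i$. If the binary expansions of $s$ and $t$ first differ at digit $i$, then
$$V_{X_H}(s,t)\le 2x_i^2/H\le2\sum_{j=i}^\infty\sigma_j^2.$$
The tree process converges uniformly, in $L^1$, as $d\to\infty$. Since $U\le0$, (2.2) gives $E\Phi_\beta(X_H)\le\lim_dEA_1$.

Let $\beta_i=\min(\beta,1/x_i)$, a nondecreasing sequence, and $y_i=\beta_i^{-1}\log Ee^{\beta_iA_i}$. Apply the subadditivity of $z\mapsto z^{\beta_i/\beta}$ in (3.2), bounding the maximum by the sum if $\beta=\infty$, and then Jensen's inequality. This gives
$$y_i\le\Big(\frac1{\beta_i}-\frac1\beta\Big)\log2+\frac{\beta_i\sigma_i^2}2+y_{i+1}=\psi_\beta(x_i)\log2+y_{i+1}.$$
As $EA_1\le y_1$, we obtain
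$$HE\Phi_\beta(X_H)\le H\log2\sum_{i\ge1}\psi_\beta(x_i)\to\int_0^\infty\psi_\beta(e^{-u})du=F(\beta).$$

For the lower bound, divide $[1/4,3/4]$ into $2m$ equal intervals and keep every other one. Repeat inside the kept intervals, for $d$ steps in all. The remaining set has measure $2^{-d-1}$, and points separated at step $i$ are at distance at least $\frac12(2m)^{-i}$. On this set, $V_{X_H}$ therefore dominates the corresponding function for the tree process with
$$\sigma_i^2=H^{-1}4^{-H}(2m)^{-2Hi}\big(1-(2m)^{-2H}\big).$$
The right side of (3.2) is convex in the $A_{i+1}^{(j)}$, so $EA_i\ge r_m(\sigma_i)+EA_{i+1}$. By (2.2),
$$E\Phi_\beta(X_H)\ge\min_{[1/4,3/4]}U-\frac{(d+1)\log2}\beta+\sum_{i=1}^dr_m(\sigma_i).$$
Taking $d=\lfloor R/(H\log 2m)\rfloor$ with $R$ fixed,
$$\liminf_{H\to0}HE\Phi_\beta(X_H)\ge-\frac{R\log2}{\beta\log2m}+\int_0^R\frac{r_m(e^{-u}\sqrt{2\log2m})}{\log2m}\,du.$$
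Let $m\to\infty$, using (3.1) and Fatou's lemma, and then let $R\to\infty$. ∎

Notice that $F(\infty)=2$. Applying the lemma to $\pm X_H$ with $a=b=0$ shows that $H\|X_H\|$ is bounded in $L^2$ as $H\to0$. For finite $\beta$ we have $\beta F(\beta)=\int_0^\beta\psi_1(x)x^{-1}dx$, whose derivative is $Q-1/\beta$. The next lemma converts a small multiplicative perturbation into a drift.

**Lemma 3.2.** *Let $\kappa=Q-1/\beta$. For $h,\ell\in C[0,1]$,*
$$E\Phi_\beta(e^{H\ell}X_H+h)-E\Phi_\beta(X_H+h+\kappa\ell)\to0\qquad\text{as }H\to0.$$

*Proof.* Denote the two arguments by $x_1$ and $x_2$. For a constant $C$ depending on $h$ and $\ell$,
$$|x_1-x_2|\le C|HX_H-\kappa|+CH^2\|X_H\|,\qquad\|x_i-X_H\|\le R_H:=C(1+H\|X_H\|).$$
The variables $R_H$ are bounded in $L^2$. By (2.1) and uniform integrability, it suffices to show that $\langle|HX_H-\kappa|\rangle_{x_i}\to0$ in probability, for $i=1,2$.

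If $\beta=\infty$, a maximizer $s$ of $x_i+U$ satisfies $\Phi_\infty(X_H)-2R_H\le X_H(s)\le\max X_H$. Lemma 3.1 gives $HX_H(s)\to2=\kappa$.

If $\beta<\infty$, then for $\delta>0$ and $0<\eta<\beta$,
$$\big\langle\mathbf 1\{\pm(HX_H-\kappa)>\delta\}\big\rangle_{X_H}\le e^{-\eta(\delta\pm\kappa)/H}\,e^{-\beta\Phi_\beta(X_H)}\int_0^1e^{(\beta\pm\eta)X_H(s)}ds.$$
By Lemma 3.1, $H$ times the logarithm of the right side converges in probability to
$$-\eta\delta\mp\eta\kappa+(\beta\pm\eta)F(\beta\pm\eta)-\beta F(\beta)=-\eta\delta+o(\eta).$$
This is negative for small $\eta$, so the left side tends to $0$ in probability. The same holds under $\langle\cdot\rangle_{x_i}$, which has density at most $e^{2\beta R_H}$ with respect to $\langle\cdot\rangle_{X_H}$. Since $H\|X_H\|$ is tight, the claim follows. ∎

The following theorem is the key relation. It expresses the symmetry of the limit under time changes of $[0,1]$.

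**Theorem 3.3.** *Let $\Psi$ be a limit functional, and let $h,v$ be polynomials with $v(0)=v(1)=0$. Then*
$$\Psi'(h)\big[v(h'+U')+Qv'\big]=\Psi''(h)[K_v],\qquad K_v(s,t)=\frac{v(s)-v(t)}{s-t}. \tag{3.3}$$

*Proof.* Note that $vU'$ is a polynomial. For small $\varepsilon>0$, $\phi(s)=s+\varepsilon v(s)$ is a diffeomorphism of $[0,1]$. Let $\theta$ be its inverse, and define
$$Y_H(s)=\phi'(s)^{-H}X_H(\phi(s)).$$
We evaluate the free energy of $Y_H$ in two ways. Limits in $H$ are taken along the subsequence defining $\Psi$, with $\varepsilon$ fixed.

First, for continuous $g$, the substitution $s=\theta(t)$ gives
$$\Phi_\beta(Y_H+g)=\Phi_\beta\big((\theta')^HX_H+g\circ\theta+U\circ\theta-U+\beta^{-1}\log\theta'\big).$$
The function $U\circ\theta-U$ is smooth on $[0,1]$, because $\theta$ fixes both endpoints. Lemma 3.2 with $\ell=\log\theta'$ yields
$$E\Phi_\beta(Y_H+g)-E\Phi_\beta(X_H)\to\Psi\big(g\circ\theta+U\circ\theta-U+Q\log\theta'\big). \tag{3.4}$$

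Second, we compare the increments of $Y_H$ and $X_H$. Put
$$w=(\phi')^{-H},\qquad z=\frac2H\Big(\frac{(1+\phi)^2}{\phi'}\Big)^H,\qquad S(s,t)=\log\frac{(\phi(s)-\phi(t))^2}{(s-t)^2\phi'(s)\phi'(t)}.$$
Since $z(s)=w(s)EX_H(\phi(s))^2$, expanding the square gives
$$V_{Y_H}(s,t)=V_{X_H}(s,t)\,e^{HS(s,t)}+(w(s)-w(t))(z(s)-z(t)).$$
Here $w'=O(H)$ and $z'=O(1)$, so the last term is $O(H(s-t)^2)$.

The function $S$ is smooth in $(\varepsilon,s,t)$, symmetric in $(s,t)$, and zero on the diagonal. Hence it is $(s-t)^2$ times a smooth function, and
$$S=\varepsilon S_1+O(\varepsilon^2(s-t)^2),\qquad S_1(s,t)=2K_v(s,t)-K_v(s,s)-K_v(t,t).$$
Using $0\le1-r^{2H}\le2H\log(1/r)$ for $0<r\le1$, we obtain
$$V_{Y_H}=V_{X_H}+2\varepsilon S_1+O(\varepsilon^2(s-t)^2)+O(H|s-t|), \tag{3.5}$$
with constants depending only on $v$.

Write the symmetric polynomial $2K_v$ as $C_+-C_-$, where $C_\pm$ are the covariances of centered Gaussian random polynomials $G_\pm$. Then $V_{G_+}-V_{G_-}=-2S_1$. Let $\xi$ be standard normal and $B$ a Brownian motion, with $G_\pm,\xi,B,X_H$ independent. By (3.5) and (2.2), for some constant $C$,
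$$E\Phi_\beta\big(Y_H+\sqrt\varepsilon\,G_++h\big)\le E\Phi_\beta\big(X_H+\sqrt\varepsilon\,G_-+C\varepsilon\xi s+C\sqrt H\,B+h\big).$$
Subtract $E\Phi_\beta(X_H)$ and let $H\to0$. The Lipschitz property removes the term containing $B$ and justifies dominated convergence in $G_\pm$ and $\xi$. By (3.4),
$$E\Psi\big((h+\sqrt\varepsilon\,G_+)\circ\theta+U\circ\theta-U+Q\log\theta'\big)\le E\Psi\big(h+\sqrt\varepsilon\,G_-+C\varepsilon\xi s\big).$$

Now let $\varepsilon\to0$. Since $\theta(s)=s-\varepsilon v(s)+O(\varepsilon^2)$ in $C^1$, the argument on the left differs from the polynomial
$$h+\sqrt\varepsilon\,G_+-\varepsilon\big(v(h'+U')+Qv'\big)$$
by a function whose norm has expectation $O(\varepsilon^{3/2})$. On each $\mathcal P_d$, $\Psi$ is smooth and Lipschitz, so its second-order Taylor remainder at $h$ is globally bounded by a multiple of the cubed increment. The terms linear in $G_\pm$ and $\xi$ have mean zero. Comparing the terms of order $\varepsilon$,
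$$\tfrac12\Psi''(h)[C_+]-\Psi'(h)\big[v(h'+U')+Qv'\big]\le\tfrac12\Psi''(h)[C_-].$$
Thus the right side of (3.3) is at most the left side. Both are linear in $v$, so replacing $v$ by $-v$ gives equality. ∎

Equations of the form (3.3) are known in random matrix theory as loop equations, or Virasoro constraints. We now show that they determine the moments. An extra parameter $\nu$ is included so that the solution can be identified afterwards. The operator $D$ in the proof is the Calogero–Sutherland operator, whose relation to these constraints appears in Awata, Matsuo, Odake and Shiraishi (1995).

**Lemma 3.4.** *There are rational functions $R_k(Q,a,b,\nu)$, $k\ge1$, with rational coefficients and with no poles in the region $Q>0$, $2Q+a+b>2\nu$, having the following property. Suppose that the parameters lie in this region, and that $\Psi$ is smooth on each $\mathcal P_d$ and satisfies (3.3) and*
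$$\Psi'(h)[1]=1+\nu\big(\Psi(h)-\Psi(0)\big). \tag{3.6}$$
*Then $\Psi'(0)[s^k]=R_k(Q,a,b,\nu)$.*

*Proof.* On polynomials without constant term in variables $p_0,p_1,\dots$, define a linear functional by
$$L(p_{k_1}\cdots p_{k_r})=\Psi^{(r)}(0)[s^{k_1},\dots,s^{k_r}].$$
By (3.6), $L(p_0)=1$, and $L(p_0P)=\nu L(P)$ if $P$ has no constant term. With $\partial_j=\partial/\partial p_j$, put
$$\mathcal L_k^c=\big(Q(k+1)+c\big)p_k+\sum_{j\ge1}jp_{j+k}\partial_j-\sum_{i=0}^kp_ip_{k-i}.$$
In (3.3) take $v=s^k-s^{k+1}$ with $k\ge1$, and $h=\sum_{j\ge1}t_js^j$. Then $vU'=as^{k-1}-(a+b)s^k$. Differentiating any number of times in the $t_j$ at $0$ gives
$$L(\mathcal L_k^{a+b}P)=L(\mathcal L_{k-1}^aP),\qquad P\in\mathbb R[p_1,p_2,\dots]. \tag{3.7}$$
For $k=1$ and $P=1$ this reads $(2Q+a+b-2\nu)L(p_1)=Q+a-\nu$.

Give $p_j$ degree $j$, and let $\Lambda_d$ be the finite-dimensional space of homogeneous elements of degree $d$ in $\mathbb R[p_1,p_2,\dots]$. For $P\in\Lambda_d$ with $d\ge2$, apply (3.7) to $k\partial_kP$, sum over $k$, and replace $p_0$ by $\nu$. The result is
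$$L(DP)=L(D'P).$$
Here $D':\Lambda_d\to\Lambda_{d-1}$ has entries which are integer polynomials in the parameters, and $D:\Lambda_d\to\Lambda_d$ is
$$D=\sum_{k\ge1}k\big(Q(k+1)+a+b-2\nu\big)p_k\partial_k+\sum_{j,k\ge1}jk\,p_{j+k}\partial_j\partial_k-\sum_{j,k\ge1}(j+k)p_jp_k\partial_{j+k}.$$

Use the inner product in which the monomials are orthogonal and $\prod p_k^{n_k}$ has squared norm $\prod k^{n_k}n_k!$. The adjoint of multiplication by $p_k$ is $k\partial_k$. The last two sums in $D$ are therefore adjoint to each other, and their difference is skew-symmetric. The first sum is diagonal with positive entries. Hence $(DP,P)>0$ for $P\ne0$, and $D$ is invertible.

It follows that $L=L\circ D'D^{-1}$ on $\Lambda_d$. Induction on $d$ completes the proof. ∎

To state the main result we need some notation for partitions. A box $\square=(i,j)$ of a partition $\lambda$ has arm length $\mathrm{arm}=\lambda_i-j$ and leg length $\mathrm{leg}=\lambda_j'-i$, where $\lambda'$ is the conjugate partition. For $0<\beta<\infty$ put $q=\beta+1/\beta$ and
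$$c_\square=(i-1)\beta+\frac{j-1}\beta,\qquad d_\square=\Big(\beta(\mathrm{leg}+1)-\frac{\mathrm{arm}}\beta\Big)\Big(\beta\,\mathrm{leg}-\frac{\mathrm{arm}+1}\beta\Big).$$
With $\prod'$ denoting a product over the boxes other than $(1,1)$, define
$$M_k(\beta,\nu)=-k\sum_{|\lambda|=k}\frac{\prod'_\square c_\square(c_\square-\nu)}{\prod_\square d_\square}\prod_\square\frac{q+a-\nu+c_\square}{2q+a+b-2\nu+c_\square}. \tag{3.8}$$
Single terms have poles at some values of $\beta$, including $\beta=1$. The proof below shows that these cancel in the sum, which is then defined by continuity.

**Theorem 3.5.** *Let $a,b\ge0$ and $\beta\in(0,\infty]$. As $H\to0$, $\tau_{H,\beta}$ converges in distribution, and*
$$\lim_{H\to0}E\tau_{H,\beta}^k=M_k\big(\min(\beta,1),0\big),\qquad k\ge1.$$
*In particular, the limiting law is the same for all $\beta\in[1,\infty]$, and the location of the supremum has limiting moments $M_k(1,0)$.*

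*Proof.* Every limit functional satisfies (3.3), and (3.6) with $\nu=0$. By Lemmas 2.1 and 3.4,
$$E\tau_{H,\beta}^k\to R_k(Q(\beta),a,b,0)$$
as $H\to0$. On $[0,1]$, convergence of the moments implies convergence in distribution. It remains to prove the identity of rational functions
$$R_k(\beta+1/\beta,a,b,\nu)=M_k(\beta,\nu). \tag{3.9}$$

Consider the Jacobi ensemble $(x_1,\dots,x_n)\in[0,1]^n$, with density proportional to $\prod_ix_i^A(1-x_i)^B\prod_{i<j}|x_i-x_j|^{2/\alpha}$, where $A,B\ge0$. For $\alpha>0$, with $\gamma_\square=\alpha(j-1)-(i-1)$, it is known that
$$Ex_1^k=k\alpha\sum_{|\lambda|=k}\frac{\prod'_\square\gamma_\square(n+\gamma_\square)}{\prod_\square(\alpha\,\mathrm{arm}+\mathrm{leg}+1)(\alpha\,\mathrm{arm}+\mathrm{leg}+\alpha)}\prod_\square\frac{\alpha(A+1)+n-1+\gamma_\square}{\alpha(A+B+2)+2n-2+\gamma_\square}.$$
This is the expansion of a power sum in Jack polynomials (Macdonald, 1995, Section VI.10), integrated by the formula of Kadell (1997). See Fyodorov and Le Doussal (2016) and Mezzadri, Reynolds and Winn (2017). By analytic continuation in $1/\alpha$, it also holds for small negative $1/\alpha$.

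Fix $n$, take $\beta>0$ small, and put $\alpha=-\beta^{-2}$, $A=\beta a$ and $B=\beta b$. Then $c_\square=-\beta\gamma_\square$, and the formula becomes $Ex_1^k=M_k(\beta,\beta n)$. For this ensemble let
$$\Psi(h)=(\beta n)^{-1}Ee^{\beta\sum_ih(x_i)}.$$
It satisfies (3.6) with $\nu=\beta n$, and $\Psi'(0)[s^k]=Ex_1^k$. Substitute $x_i+\varepsilon v(x_i)$ for $x_i$ in the integral defining $\Psi(h)$, and differentiate at $\varepsilon=0$. Using $K_v(s,s)=v'(s)$, we get
$$E\Big[e^{\beta\sum_ih(x_i)}\Big(\sum_i\big((1+\beta^2)v'+\beta v(h'+U')\big)(x_i)-\beta^2\sum_{i,j}K_v(x_i,x_j)\Big)\Big]=0.$$
This is (3.3) with $Q=\beta+1/\beta$. By Lemma 3.4, (3.9) holds at $\nu=\beta n$ for every positive integer $n$ and all sufficiently small $\beta$. Both sides are rational in $(\beta,n)$, so they coincide. The left side has no poles for $\beta>0$ and $\nu<q$, which proves the cancellation claimed after (3.8). ∎

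The proof explains both parts of the freezing-duality conjecture for this observable. The limit depends on the temperature only through $Q$. At high temperature $Q=\beta+1/\beta$, which is invariant under $\beta\mapsto1/\beta$, and $Q$ stays constant beyond the self-dual point.

**Corollary 3.6.** *For $\beta\in[1,\infty]$, the limiting law has mean and variance*
$$\frac{a+2}{a+b+4}\qquad\text{and}\qquad\frac{(a+2)(b+2)(2a+2b+9)}{(a+b+4)^2(a+b+5)^2}.$$
*All the limiting moments of $\tau_H$ are rational, and $E\tau_H^2\to17/50$, $\operatorname{Var}\tau_H\to9/100$.*

*Proof.* Take $Q=2$ and $\nu=0$. The mean was found in the proof of Lemma 3.4. The choices $(k,P)=(1,p_1)$ and $(2,1)$ in (3.7) give
$$(a+b+4)L(p_1^2)+L(p_2)=L(p_1),\qquad(a+b+6)L(p_2)-L(p_1^2)=(a+4)L(p_1).$$
Solving for $L(p_2)$ gives the variance. Rationality follows from Lemma 3.4. ∎

Continuing to degree four gives $E\tau_H^4\to311/1470$. These values agree with those of Fyodorov and Le Doussal.

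Let $f_H$ be the density of $\tau_H$ in $(0,1)$. Shen (2016) showed that it is a mixture, under a sub-probability measure on $u\in(0,1)$, of the densities
$$t\mapsto\frac{\min\{(1-u)/(1-t),\,u/t\}}{-u\log u-(1-u)\log(1-u)}.$$
In particular, the functions $t(1-t)f_H(t)$ are concave and uniformly bounded. This improves the mode of convergence.

**Corollary 3.7.** *The limiting law of $\tau_H$ has a density $f_0$, and $t(1-t)f_0(t)$ is concave. As $H\to0$, $f_H\to f_0$ locally uniformly on $(0,1)$, and the law of $\tau_H$ converges in total variation.*

*Proof.* Uniformly bounded concave functions are relatively compact for locally uniform convergence on $(0,1)$. By Theorem 3.5, $f_H$ therefore converges in this sense to a density $f_0$ of the limiting law restricted to $(0,1)$. By symmetry and Scheffé's lemma, it remains to exclude an atom at $0$.

Choose $g\in C_c^\infty(-1,1)$ with $0\le g\le1$ and $g(0)=1$. Let $g_\delta=g(\cdot/\delta)$ for $0<\delta<1$, and let $\tau'$ maximize $X_H-g_\delta$ on $[0,1]$. Then
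$$g_\delta(\tau')\le\max_{[0,1]}X_H-\max_{[\delta,1]}X_H.$$
By self-similarity and stationarity of the increments, the right side has mean $(1-(1-\delta)^H)E\max_{[0,1]} X_H$. This tends to $-2\log(1-\delta)$ by Lemma 3.1. The Cauchy–Schwarz inequality gives
$$\big(Eg_\delta(\tau_H)\big)^2\le E\big[g_\delta(\tau_H)D_H(-g_\delta)\big]\,E\big[D_H(-g_\delta)^{-1}\big]=e^{\sigma_H^2(g_\delta)}Eg_\delta(\tau').$$
The limit in (2.4) is the same for all $g_\delta$. So the mass of the limiting law at $0$ is $O(\sqrt\delta)$ as $\delta\to0$, hence zero. ∎

**Remark 3.8.** For distinct $s,t>0$, the correlation of $B_H(s)$ and $B_H(t)$ tends to $1/2$. The variance of the time in $[0,1]$ during which $B_H$ is positive therefore tends to $(2\pi)^{-1}\arcsin(1/2)=1/12$. This time and $\tau_H$ have the same law for Brownian motion. By Corollary 3.6 their laws differ for all sufficiently small $H$, in agreement with the prediction of Sadhu, Delorme and Wiese (2018).

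We close this section with the logarithmically correlated field itself. Let $0<\beta<1$, and let $\mu$ be the Gaussian multiplicative chaos on $[0,1]$ with kernel $-2\beta^2\log|s-t|$ and mean Lebesgue measure. The mass of every interval has finite moments of all orders $n\le1$ (Rhodes and Vargas, 2014). We also use Kahane's inequality (Kahane, 1985; Shamov, 2016): for subcritical chaoses with the same mean measure, a pointwise larger kernel gives a total mass which is larger in the convex order. The next result justifies the replica continuation for every real $n<1$.

**Proposition 3.9.** *Let $Z=\int e^{\beta U}d\mu$. For all real $n<1$ and integers $k\ge1$,*
$$E\Big[Z^{n-1}\int_0^1s^ke^{\beta U(s)}\mu(ds)\Big]=E[Z^n]\,M_k(\beta,\beta n).$$

*Proof.* By continuity we may assume $n\ne0$. Let
$$\Psi(h)=\frac{E\big(\int e^{\beta(h+U)}d\mu\big)^n}{\beta n\,E Z^n}.$$
This functional is smooth on $C[0,1]$, its derivatives grow at most exponentially, and it satisfies (3.6) with $\nu=\beta n$.

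Take $\phi,\theta,G_\pm,C_\pm$ as in the proof of Theorem 3.3. The measure $\tilde\mu(ds)=\phi'(s)^{-1}\mu(\phi(ds))$ is a chaos with mean Lebesgue measure and kernel
$$-2\beta^2\log|\phi(s)-\phi(t)|=-2\beta^2\log|s-t|-2\varepsilon\beta^2K_v(s,t)+O(\varepsilon^2).$$
Put $g_\pm(s)=\sqrt\varepsilon\,G_\pm(s)-\frac12\beta\varepsilon C_\pm(s,s)$. The kernels of the chaoses $e^{\beta g_+}\tilde\mu$ and $e^{\beta g_-}\mu$ differ uniformly by $O(\varepsilon^2)$. Adding a constant to a kernel multiplies the chaos by an independent lognormal variable. Thus Kahane's inequality, applied in both directions, gives
$$E\Psi\big((h+g_+)\circ\theta+U\circ\theta-U+\beta^{-1}\log\theta'\big)=E\Psi(h+g_-)+O(\varepsilon^2).$$
Expand to order $\varepsilon$ as before. Since $C_+(s,s)-C_-(s,s)=2v'(s)$, we obtain (3.3) with $Q=\beta+1/\beta$. Lemma 3.4 and (3.9) conclude the proof. ∎

Taking $n=0$ and $a=b=0$ shows that the limiting law of $\tau_H$ is also the limit, as $\beta\uparrow1$, of the law of a point sampled from $\mu$. Fyodorov and Le Doussal regularize their field by a small-scale cutoff, whereas Theorem 3.5 regularizes it by taking $H>0$. We do not treat the cutoff version for $\beta\ge1$, nor their companion prediction for characteristic polynomials of random matrices.

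## 4. Supremum location near the Brownian motion

In this section we consider $H$ close to $1/2$. Let $A$ have the arcsine law, and for $l,m>0$ define
$$\mathcal E(l,m)=l\log\Big(1+\frac ml\Big)+m\log\Big(1+\frac lm\Big),\qquad e(l,m)=\frac{\mathcal E(l,m)}{4\pi(lm)^{3/2}}.$$

**Proposition 4.1.** *For $g\in C^\infty[0,1]$, the function $H\mapsto Eg(\tau_H)$ is differentiable on $(0,1)$. With $Y=(1-l-m)A$, its derivative at $1/2$ is*
$$\mathcal D(g)=\iint_{l,m>0,\ l+m<1}e(l,m)\,E\big[g(Y+l+m)-g(Y+l)-g(Y+m)+g(Y)\big]\,dl\,dm.$$

*Proof.* Following Bisewski, Dębicki and Rolski (2022), we differentiate along a coupling. Extend $g$ to an element of $C_c^\infty(\mathbb R)$, and use the same noise in (2.3) for all $H$. Kolmogorov's criterion, applied to the differentiated integrals, shows that $B_H\in C[0,1]$ and $N_H(g)$ are almost surely continuously differentiable in $H$. By Fernique's theorem, they and their derivatives $\dot B_H$, $\dot N_H(g)$ have square integrable suprema over compact sets of $H$.

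Let $T$ be $[0,1]$ or the grid $\{0,1/n,\dots,1\}$, and let $\tau_T$ maximize $B_H$ on $T$. Differentiating the Cameron–Martin formula gives
$$Eg(\tau_T)=g(0)+E\big[N_H(g)\max_TB_H\big].$$
As the maximizer is almost surely unique, dominated convergence gives
$$\partial_HEg(\tau_T)=E\big[\dot N_H(g)B_H(\tau_T)+N_H(g)\dot B_H(\tau_T)\big].$$
The grid maximizers converge almost surely to $\tau_H$. Hence the derivative for $[0,1]$ is the limit of the derivatives for the grids.

The grid maximizer equals $j/n$ with probability $\pi_H(j,n-j)$, where
$$\pi_H(j,k)=P\big(B_H(i)\le0\text{ for all integers }-j\le i\le k\big).$$
We use the formula of Plackett (1954). The derivative of a centered Gaussian orthant probability in one off-diagonal covariance is the density of those two coordinates at $(0,0)$, times the conditional probability of the orthant given that both vanish.

Rescale the coordinates so that their variances keep the values they have at $H=1/2$. The covariance of the coordinates $l$ and $l+m$ then has derivative $m\log(1+l/m)$ at $H=1/2$. That of the coordinates $-l$ and $m$ has derivative $-\mathcal E(l,m)$.

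At $H=1/2$ the two sides are independent Gaussian random walks. By Sparre Andersen's theorem, such a walk stays nonpositive for $i$ steps with probability $u_i=\binom{2i}i4^{-i}$. By cyclic symmetry, a bridge of $l$ steps stays nonpositive with probability $1/l$. Including the density of its endpoint, each such bridge contributes a factor $(2\pi)^{-1/2}l^{-3/2}$. Put $u_i=0$ for $i<0$, and symmetrize the same-side terms in $l$ and $m$. We obtain
$$\partial_H\pi_H(j,k)\big|_{H=1/2}=\sum_{l,m\ge1}e(l,m)\big[u_{j-l-m}u_k+u_ju_{k-l-m}-2u_{j-l}u_{k-m}\big].$$
After another symmetrization, the derivative of $Eg(\tau_T)$ for the grid becomes
$$\sum_{l+m\le n}e(l,m)\sum_{i=0}^{n-l-m}u_iu_{n-l-m-i}\Big[g\Big(\frac{i+l+m}n\Big)-g\Big(\frac{i+l}n\Big)-g\Big(\frac{i+m}n\Big)+g\Big(\frac in\Big)\Big].$$
The weights in the inner sum form the discrete arcsine law, which converges after rescaling to the law of $A$. The bracket is $lm/n^2$ times an average of $g''$. The function $lm\,e(l,m)$ is bounded, continuous and homogeneous of degree zero. Hence this Riemann sum converges to $\mathcal D(g)$. ∎

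**Theorem 4.2.** *For $g\in C^\infty[0,1]$, as $\varepsilon\to0$,*
$$Eg(\tau_{1/2+\varepsilon})=\int_0^1g(t)\,\frac{1+\varepsilon\mathcal G(t)}{\pi\sqrt{t(1-t)}}\,dt+o(\varepsilon),$$
*where*
$$\mathcal G(t)=-\log\big(t(1-t)\big)+2\sqrt{\frac{1-t}t}\,\arcsin\sqrt t+2\sqrt{\frac t{1-t}}\,\arccos\sqrt t-8\log2.$$

*Proof.* For $z>0$ let
$$g_z(t)=\frac1{zt+1-t}=\int_0^\infty e^{-u(zt+1-t)}du.$$
Apply $\mathcal D$ under the integral. The measure $e(l,m)\,dl\,dm$ is scale invariant and $Eg_z(A)=z^{-1/2}$. Rescaling $(l,m)$ by $u$ and integrating over $u$ therefore gives $\mathcal D(g_z)=z^{-1/2}I(\sqrt z)$, where
$$I(r)=\int_0^\infty\!\!\int_0^\infty e(l,m)\big(e^{-r^2l}-e^{-l}\big)\big(e^{-r^2m}-e^{-m}\big)\,dl\,dm.$$
We have $\mathcal E(l,m)=\int_0^\infty(1-e^{-yl})(1-e^{-ym})y^{-2}dy$ and $\int_0^\infty(1-e^{-xl})l^{-3/2}dl=2\sqrt{\pi x}$. Consequently
$$I(r)=\int_0^\infty\big(\chi_r(y)-\chi_1(y)\big)^2dy,\qquad\chi_r(y)=\frac1{r+\sqrt{r^2+y}}.$$

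As $R\to\infty$, $\int_0^R\chi_r^2\,dy=\log R-2\log(2r)-1+o(1)$. The substitution $p=\sqrt{r^2+y}+\sqrt{1+y}$ turns $\chi_r\chi_1\,dy$ into
$$\Big(\frac2p-\frac{1/r}{p-r+1}-\frac r{p+r-1}+\frac{r+1/r}{p+r+1}-\frac{2(r+1)}{(p+r+1)^2}\Big)dp,\qquad p\ge r+1.$$
Integrating and collecting terms,
$$I(r)=2(1+r)\log(1+1/r)+2(1+1/r)\log(1+r)-8\log2.$$

Thus $z^{-1/2}I(\sqrt z)$ is holomorphic off $(-\infty,0]$ and has continuous boundary values on both sides of $(-\infty,0)$. It is $O(|z|^{-1/2}(1+|\log|z||))$. Cauchy's formula on a keyhole contour gives
$$\mathcal D(g_z)=\frac1\pi\int_0^\infty\frac{\operatorname{Re}I(i\sqrt x)}{(x+z)\sqrt x}\,dx.$$
For $x=(1-t)/t$ we have $\operatorname{Re}I(i\sqrt x)=\mathcal G(t)$. Hence
$$\mathcal D(g)=\int_0^1\frac{g(t)\,\mathcal G(t)}{\pi\sqrt{t(1-t)}}\,dt$$
for $g=g_z$. Both sides are continuous in $g\in C^2[0,1]$. Expanding at $z=1$ gives the identity for polynomials, and so for all smooth $g$. Proposition 4.1 completes the proof. ∎

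Theorem 4.2 is the first-order term of equations (7) and (8) in Delorme and Wiese (2015), tested against smooth functions and with the normalizing constant evaluated. An explicit description of the law of $\tau_H$ for a fixed $H\in(0,1)$ other than $1/2$ remains open.
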